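# Mapping class group averages and ensembles of rational CFTs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Romaidis and Runkel showed that mapping class group averages are proportional to correlators of a rational CFT if the chiral representation is irreducible and has finite image. We treat all unitary modular fusion categories $\mathcal C$, with neither hypothesis. On a surface of genus at least $2(\dim\mathcal C)^2$, with arbitrary field insertions, every mapping class group invariant is a sum of CFT correlators. This proves the completeness conjecture behind the ensemble holography of Dymarsky–Shapere and Barbar, and yields a Siegel–Weil formula on surfaces of every genus. We deduce that above the same bound the chiral representations are irreducible if and only if $\mathcal C$ admits only one full CFT.

## 1 Introduction

In three-dimensional gravity one would like to sum over all manifolds with a given boundary $\Sigma$. Regluing the boundary of one such manifold produces a family indexed by the mapping class group. This family contributes the average $\langle x\rangle_\Sigma$ of a state $x$, called the seed [MW]. Holography suggests that the result is a CFT correlator, or an ensemble average of correlators. In this paper we determine these averages for all unitary Reshetikhin–Turaev (RT) theories once the genus exceeds an explicit bound.

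Let $\mathcal C$ be a modular fusion category (MFC). A full rational CFT with chiral data $\mathcal C$ is specified by a Morita class $[A]$ of simple special symmetric Frobenius algebras [FRS]. Its correlators are invariant vectors in the state space $V^{\mathcal C}(\widehat\Sigma)$ of the double $\widehat\Sigma=\Sigma\sqcup-\Sigma$.

Extending the Ising computations of [CGH, JLL], Romaidis and Runkel proved that these correlators are proportional to the average of any non-degenerate seed [RR2, Thm. 1.1]. They assume that the representation $V^{\mathcal C}(\Sigma)$ is irreducible and has finite image ("property F"), and they verify this for Ising-type categories. Both assumptions are restrictive. Property F on all surfaces forces $\mathcal C$ to be weakly integral [LR, ABC], and irreducibility in all genera forces $[A]$ to be unique [RR1]. Without irreducibility, torus averages can contain modular invariants which belong to no CFT [CGH].

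Dymarsky and Shapere proposed to average at very large genus and then remove the extra handles [DS1]. Their argument, and Barbar's computation of the resulting weights, rest on the conjecture that at large genus the CFT partition functions span the invariants [Ba, Sec. 3.1]. Results in this direction exist for pointed categories, through self-dual codes [NRS], and for finite gauge groups [DT]. We are not aware of an earlier proof in general. Our first result proves the conjecture, with an explicit bound and with field insertions (see Theorem 3.2).

**Theorem 1.1.** *Let $\mathcal C$ be a unitary MFC and let $\Sigma$ be a connected surface of genus $g\ge2(\dim\mathcal C)^2$ with any number of framed points. Then every mapping class group invariant in $V^{\mathcal C}(\widehat\Sigma)$ is a sum of correlators. In particular, every seed $x$ satisfies*
$$\langle x\rangle_\Sigma=\sum_{[A]}\operatorname{Cor}_A(\Sigma;v_A)$$
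*for unique field insertions $v_A$ invariant under the automorphisms of the full centre $Z(A)$.*

Here the average is the Haar integral over the closure of the image, so no finiteness is needed. On a surface of arbitrary genus, let $\langle x\rangle^{(k)}_\Sigma$ be obtained by adding $k$ handles, averaging, and capping the handles off again. Our second result identifies the weights (see Theorem 3.3).

**Theorem 1.2.** *Let $\mathcal C$ be a unitary MFC and let $\Sigma$ be connected of any genus $g$. Every seed $x$ satisfies*
$$\langle x\rangle_\Sigma^{(k)}=(\dim\mathcal C)^{1-g}\sum_{[A]}\frac{\operatorname{Cor}_A(\Sigma;x_A)}{|\operatorname{Aut}Z(A)|}+O(2^{-k}),$$
*where the insertions $x_A$ depend explicitly and linearly on $x$. For the vacuum seed, $x_A=1$.*

We also obtain a converse, in large genus, to the main theorem of [RR1] (see Theorem 5.1).

**Theorem 1.3.** *Let $\mathcal C$ be a unitary MFC and let $\Sigma$ be connected of genus $g\ge2(\dim\mathcal C)^2$, without framed points. The dimension of the commutant of the mapping class group on $V^{\mathcal C}(\Sigma)$ equals the number of Morita classes $[A]$.*

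The main step in the proof is a positivity estimate, Lemma 4.2. It shows that in large genus the state space is spanned by states with an empty handle. This is a quantum version of a pigeonhole argument for finite groups [DT, Prop. 6.16], and it lets us extend a single invariant to surfaces of all genera. We then recover algebras from the extended invariant by classical invariant theory. That method comes from work on trace identities and edge colouring models [Pr, Sz, DGL].

The paper is organised as follows. Section 2 recalls state spaces and correlators and computes their overlaps. Section 3 states the completeness theorem and derives the formula for averages from it. Completeness is proved in Section 4. Sections 5 and 6 contain the applications to irreducibility and to 3D gravity.

#### Conventions

We work with a unitary MFC $\mathcal D$ over $\mathbb C$. Its simple objects are $i\in I$, with duals $\bar i\in I$, dimensions $d_i$ and twists $\theta_i$. We put
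$$D=\Big(\sum_{i\in I}d_i^2\Big)^{1/2},\qquad h=\lfloor D^2\rfloor .$$
We assume $\sum_i\theta_id_i^2=D$, so that the RT TQFT has no gluing anomaly. This holds for $\mathcal D=\mathcal C\boxtimes\mathcal C^{\rm rev}$ with $\mathcal C$ any unitary MFC, and in that case $D=\dim\mathcal C$.

## 2 State spaces and Lagrangian algebras

In this section we collect the properties of the RT TQFT that we need and describe the invariants defined by Lagrangian algebras.

### 2.1 State spaces and handles

Fix $n\ge0$ and labels $X_1,\dots,X_n\in I$. Other labels reduce to these by duality and additivity. Unless stated otherwise, a surface is closed and oriented and carries $n$ numbered framed points with these labels. Diffeomorphisms preserve all of this data, and curves and subsurfaces avoid the framed points. We write $\Sigma_g$ for a connected surface of genus $g$ and $\operatorname{PMod}(\Sigma_g)$ for its pure framed mapping class group.

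We use the following facts from [Tu, Ch. IV].

**(V1)** A 3-manifold $N$ with a ribbon graph defines a vector $\mathcal Z(N)\in V(\partial N)$. This vector is natural under diffeomorphisms and obeys the graphical calculus of $\mathcal D$ inside balls. State spaces are Hilbert spaces, and reflecting a bordism gives the adjoint operator. In particular, mapping classes act unitarily.

**(V2)** Choose $e_i:i\otimes\bar i\to\mathbf 1$ with $e_ie_i^\dagger=d_i$ and $e_{\mathbf 1}=\mathrm{id}$. Then
$$V(\Sigma_g)\cong\bigoplus_{\mathbf i\in I^g}V_{\mathbf i},\qquad V_{\mathbf i}=\mathcal D(\mathbf 1,X_1\otimes\dots\otimes X_n\otimes i_1\otimes\bar i_1\otimes\dots\otimes i_g\otimes\bar i_g).$$
A morphism $f\in V_{\mathbf i}$ corresponds to the standard handlebody with coupon $f$, whose $k$-th pair of strands is closed through the $k$-th handle by $e_{i_k}$. The sum is orthogonal, and on $V_{\mathbf i}$ the scalar product is
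$$(f',f)=D^{g-1}(d_{i_1}\cdots d_{i_g})^{-1}f'^\dagger f.\tag{2.1}$$

**(V3)** For a simple closed curve $\gamma\subset\Sigma$, let $\Sigma_\gamma$ be obtained by cutting along $\gamma$ and gluing in two discs. The space $V(\Sigma_\gamma)$ is the summand with label $\mathbf 1$ in the gluing decomposition of $V(\Sigma)$ along $\gamma$. Its inclusion $\iota_\gamma$ is given by attaching an empty 1-handle. Its projection $\pi_\gamma$ is $D^{-1}$ times the map given by attaching a 2-handle along $\gamma$. We have
$$\Pi_\gamma:=\iota_\gamma\pi_\gamma=D^{-2}\sum_{i\in I}d_i\,O_i(\gamma),\tag{2.2}$$
where $O_i(\gamma)$ inserts an $i$-labelled ribbon along $\gamma$ with the surface framing. Operations of these kinds, and Dehn twists, commute when their supports are disjoint.

We write $\iota:V(\Sigma_g)\to V(\Sigma_{g+1})$ and $\pi$ for the inclusion of, and the projection to, the summands with $i_{g+1}=\mathbf 1$.

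For $g\ge2$, the group $\operatorname{PMod}(\Sigma_g)$ is generated by the Dehn twists along curves $\alpha_k,\beta_k$ $(k\le g)$, $\gamma_k$ $(k<g)$, $\delta_a$ $(a<n)$ and small circles $\lambda_a$ around the framed points. See [FM, Sec. 4.4.4] and the picture in [RR2, Sec. 2.1]. The curve $\alpha_k$ meets $\beta_k$ once, $\gamma_k$ meets $\beta_k$ and $\beta_{k+1}$ once each, and $\delta_a$ meets $\beta_1$ once. There are no other intersections.

### 2.2 Correlators of Lagrangian algebras

**Definition 2.1.** A *Lagrangian algebra* is a commutative Frobenius algebra $(L,m,\eta,\Delta,\varepsilon)$ in $\mathcal D$ with $\mathcal D(\mathbf 1,L)=\mathbb C\eta$, $\theta_L=\mathrm{id}$ and $\dim L=D$. We normalise it by $\varepsilon\eta=1$.

The product then determines the other structure maps, $L$ is symmetric, and $m\Delta=D\,\mathrm{id}$. The $L$-modules form a fusion category with unit $L$, in which a module $M$ has Frobenius–Perron dimension $\dim(M)/D$. Every local module is a sum of copies of $L$. For these facts see [KO, DMNO].

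The space of *field insertions* and its dual are
$$F_L=\bigotimes_{a=1}^n\mathcal D(L,X_a),\qquad F_L^*=\bigotimes_{a=1}^n\mathcal D(X_a,L),\qquad [w,v]=\prod_a\operatorname{tr}(w_av_a).$$
Algebra isomorphisms act on both spaces by composition.

Define $\kappa_i\in\mathcal D(i,L)\otimes\mathcal D(\bar i,L)$ and $\bar\kappa_i\in\mathcal D(L,i)\otimes\mathcal D(L,\bar i)$ by
$$\Delta\eta=\sum_i\kappa_i\,e_i^\dagger,\qquad \varepsilon m=\sum_ie_i\,\bar\kappa_i.$$
By non-degeneracy we can write $\kappa_i=\sum_ra_r\otimes a'_r$ and $\bar\kappa_i=\sum_rz_r\otimes z'_r$, where each of the four families is a basis. Let $e'_i:\bar i\otimes i\to\mathbf 1$ satisfy the zigzag identities with $e_i^\dagger$, so that $e'_ie_i'^\dagger=d_i$. The zigzag identities for $L$ become
$$\varepsilon m(a'_r\otimes a_s)=\delta_{rs}\,e'_i,\qquad (z'_r\otimes z_s)\Delta\eta=\delta_{rs}\,e_i'^\dagger.\tag{2.3}$$

Write $m^{(r)}$ and $\Delta^{(r)}$ for the iterated product and coproduct. For $v\in F_L$, the *correlator* is
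$$\operatorname{Cor}_L(\Sigma_g;v)=\sum_{\mathbf i\in I^g}(v\otimes\bar\kappa_{i_1}\otimes\dots\otimes\bar\kappa_{i_g})\,\Delta^{(n+2g)}\eta.\tag{2.4}$$
This is the state of the handlebody with an $L$-labelled graph along its spine. For $w\in F_L^*$ we define a linear form on $V(\Sigma_g)$ by
$$\phi_{L,w}(f)=(d_{i_1}\cdots d_{i_g})^{-1}\,\varepsilon\,m^{(n+2g)}(w\otimes\kappa_{i_1}\otimes\dots\otimes\kappa_{i_g})\,f,\qquad f\in V_{\mathbf i}.\tag{2.5}$$

Taking adjoints of all structure maps turns $L$ into a Lagrangian algebra $L^\dagger$, and $L^{\dagger\dagger}=L$. By (2.1),
$$\phi_{L,w}=D^{1-g}\big(\operatorname{Cor}_{L^\dagger}(\Sigma_g;w^\dagger),\,-\,\big).\tag{2.6}$$

The next statement is known [KR2, KLR, RR1]. We recall the argument.

**Proposition 2.2.** *The vectors (2.4) and the forms (2.5) are $\operatorname{PMod}(\Sigma_g)$-invariant. Moreover,*
$$\pi\operatorname{Cor}_L(\Sigma_{g+1};v)=\operatorname{Cor}_L(\Sigma_g;v),\qquad \phi_{L,w}\circ\iota=\phi_{L,w}.\tag{2.7}$$

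*Proof.* Equation (2.7) follows from $\bar\kappa_{\mathbf 1}=\varepsilon\otimes\varepsilon$ and $\kappa_{\mathbf 1}=\eta\otimes\eta$. Every mapping class has a representative which extends over an added handle. By (2.6) and (2.7) it is therefore enough to treat (2.4) for $g\ge2$.

Each of $\alpha_k,\gamma_k,\delta_a,\lambda_a$ bounds a disc in the handlebody which meets consecutive outputs of $\Delta^{(n+2g)}$. The Dehn twist acts by the twist on these strands, and $\theta_{L^{\otimes r}}\Delta^{(r)}=\Delta^{(r)}\theta_L=\Delta^{(r)}$.

Embed the handlebody in $S^3$ so that $\beta_k$ bounds a disc in the complementary handlebody. The dual of $V(\Sigma_g)$ is spanned by graphs in the complement which meet this disc in one strand with a simple label $j$. The Dehn twist acts on such a graph by $\theta_j^{\pm1}$.

In the pairing with (2.4), the $k$-th $L$-loop encircles this strand. Together with the leg attaching it to the rest of the graph, it gives $D(\varepsilon\otimes\mathrm{id}_j)P$, where $P$ projects $L\otimes j$ onto its largest local submodule [KO, Lem. 4.3]. Local modules are sums of copies of $L$, so $P=0$ unless $j$ occurs in $L$. In that case $\theta_j=1$. ∎

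**Remark 2.3.** Let $\mathcal D=\mathcal C\boxtimes\mathcal C^{\rm rev}$ and $X_a=l_a\boxtimes\bar l_a$. There are equivariant isomorphisms
$$V(\Sigma)\cong V^{\mathcal C}(\widehat\Sigma)\cong\operatorname{End}V^{\mathcal C}(\Sigma).$$
The full centre $A\mapsto Z(A)$ is a bijection from Morita classes of simple special symmetric Frobenius algebras in $\mathcal C$ to isomorphism classes of Lagrangian algebras in $\mathcal D$ [KR1, KR2]. Up to a non-zero normalisation, (2.4) for $L=Z(A)$ is the bulk correlator of the CFT defined by $A$, see [KLR] and [RR1, Sec. 3]. This is the meaning of $\operatorname{Cor}_A$ in the introduction.

### 2.3 Overlaps of correlators

For $n=0$, the large genus behaviour of the following overlap was found in [Ba] by viewing it as the partition function of a 2D TQFT. We give an algebraic proof which includes insertions.

Let $L,L'$ be Lagrangian algebras. Equip $Q=\mathcal D(L',L)$ with the product and the linear form
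$$x*y=m(x\otimes y)\Delta',\qquad t(x)=\varepsilon x\eta'.$$
The product is associative and commutative, with unit $\eta\varepsilon'$.

**Proposition 2.4.** *The algebra $Q$ is semisimple. For a primitive idempotent $p\in Q$, let $\chi_p$ be its character and put $\mu_p=D\,t(p)$.*

1. *We have $\sum_p\mu_p=D$, and for each $p$ either $\mu_p=1$ or $\mu_p\ge2$.*
2. *The idempotents with $\mu_p=1$ are exactly the elements $\psi/D$, where $\psi:L'\to L$ is an algebra isomorphism. For these, $\chi_p(x)=\operatorname{tr}(x\psi^{-1})$.*
3. *For pure tensors $w\in F_L^*$ and $v\in F_{L'}$,*
$$\phi_{L,w}\big(\operatorname{Cor}_{L'}(\Sigma_g;v)\big)=D^{g-1}\sum_p\mu_p^{1-g}\prod_{a=1}^n\chi_p(w_av_a).\tag{2.8}$$

*In particular, $\operatorname{Aut}L$ is finite, and as $g\to\infty$,*
$$D^{1-g}\phi_{L,w}\big(\operatorname{Cor}_{L'}(\Sigma_g;v)\big)=\sum_{\psi:L'\cong L}[w,\psi.v]+O(2^{-g}).\tag{2.9}$$

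*Proof.* For $x\in Q$ put $\hat x=(m\otimes\mathrm{id})(\mathrm{id}\otimes x\otimes\mathrm{id})(\mathrm{id}\otimes\Delta')$. This is an endomorphism of the free $L$-$L'$-bimodule $L\otimes L'$. Such endomorphisms correspond to $\mathcal D(\mathbf 1,L\otimes L')\cong Q$, and $x\mapsto\hat x$ is an algebra isomorphism onto them. Bimodules over separable algebras are semisimple, so $Q$ is semisimple. As $Q$ is commutative, the images $B_p$ of the $\hat p$ are pairwise non-isomorphic simple bimodules.

*Part 1.* The partial trace of $m$ is a multiple of $\varepsilon$, and composing with $\eta$ shows that it is $D\varepsilon$. Likewise the partial trace of $\Delta'$ is $D\eta'$. Thus $\operatorname{tr}\hat x=D^2t(x)$, so $\mu_p=\dim(B_p)/D$ and $\sum_p\mu_p=D$.

Since $B_p$ is a non-zero quotient of the free bimodule, $\mathcal D(\mathbf 1,B_p)\neq0$. Hence $B_p$ contains $L$ as a left submodule. A complement is either zero or has Frobenius–Perron dimension at least $1$.

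*Part 2.* If $\mu_p=1$, identify $B_p=L$ as a left module. The right action is then $\rho=m(\mathrm{id}\otimes\psi)$ for a unital algebra morphism $\psi:L'\to L$. This morphism is injective because $L'$ is a simple $L'$-module, and it is invertible because the dimensions agree.

The map $\rho:L\otimes L'\to B_p$ is a bimodule morphism, so $\rho\hat x=\chi_p(x)\rho$. Composing with $\varepsilon$ and $\eta\otimes\eta'$ gives
$$\chi_p(x)=t(x*\psi)=\operatorname{tr}(x\psi^{-1}).$$
We also have $\chi_p(x)=D\,t(x*p)$. The form $t(x*y)$ is non-degenerate by part 1, so $p=\psi/D$.

Conversely, an isomorphism $\psi$ satisfies $\psi*\psi=D\psi$ and $t(\psi)=1$. By part 1, the idempotent $\psi/D$ is primitive.

*Part 3.* Equations (2.4) and (2.5) express the left side of (2.8) as
$$t\big((w_1v_1)*\dots*(w_nv_n)*\Omega^{*g}\big),\qquad \Omega=\sum_{i,r,s}d_i^{-1}(a_rz_s)*(a'_rz'_s).$$
Here $a_r,a'_r$ are the bases for $L$ and $z_s,z'_s$ are those for $L'$. By (2.3), the elements $a_rz_s$ and $d_i^{-1}a'_rz'_s$ form dual bases of $Q$ for the form $t(x*y)$. Computing $\Omega$ with the dual bases $p$ and $p/t(p)$ instead gives $\Omega=\sum_p(D/\mu_p)\,p$. This proves (2.8).

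Finally, (2.9) follows from parts 2 and 3 and the bound
$$\sum_{\mu_p\ge2}\mu_p^{1-g}\le2^{-g}\sum_p\mu_p=2^{-g}D.\tag{2.10}$$
∎

## 3 Averages as sums of correlators

In this section we define averages without a finiteness assumption and express them through correlators. Sums over $[L]$ run over isomorphism classes of Lagrangian algebras.

### 3.1 Averages without property F

**Definition 3.1.** Let $K$ be the closure of the image of $\operatorname{PMod}(\Sigma_g)$ in the unitary group of $V(\Sigma_g)$. For $x\in V(\Sigma_g)$ and $k\ge0$ we set
$$\langle x\rangle_{\Sigma_g}=\int_Ku.x\,du,\qquad \langle x\rangle^{(k)}_{\Sigma_g}=D^k\,\pi^k\langle\iota^kx\rangle_{\Sigma_{g+k}},$$
where $du$ is the Haar probability measure.

The first map is the orthogonal projection onto the invariants. If the image is finite, it is the finite average used in [RR2].

It is also the limit of the expectation of $f.x$ when $f$ follows a lazy symmetric random walk on the Dehn twist generators. Indeed, one step of the walk is a self-adjoint operator with spectrum in $[0,1]$, and its fixed vectors are the invariants.

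Allowing mapping classes which permute equally labelled points only adds a finite symmetrisation of the insertions.

### 3.2 Main correspondence

**Theorem 3.2.** *For $g\ge2h$, the map*
$$\bigoplus_{[L]}F_L^{\operatorname{Aut}L}\longrightarrow V(\Sigma_g)^{\operatorname{PMod}(\Sigma_g)},\qquad (v_L)\longmapsto\sum_{[L]}\operatorname{Cor}_L(\Sigma_g;v_L),$$
*is an isomorphism. It is injective already for $g\ge h-1$.*

The bound depends neither on the number of insertions nor on their labels. The proof occupies Section 4. By Remark 2.3, Theorem 1.1 is the case $\mathcal D=\mathcal C\boxtimes\mathcal C^{\rm rev}$.

We first derive the formula for averages. For a seed $x\in V(\Sigma_g)$, define $x_L\in F_L$ by
$$[w,x_L]=\phi_{L,w}(x)\quad\text{for all }w\in F_L^*.$$
Automorphisms of $L$ preserve $m$, $\varepsilon$ and $\kappa_i$, so $x_L$ is $\operatorname{Aut}L$-invariant.

For $n=0$ we write $\operatorname{Cor}_L(\Sigma_g)$ for the correlator with $v=1$. The empty handlebody gives the vacuum seed $x_{\rm vac}$, and $(x_{\rm vac})_L=1$ by (2.5).

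**Theorem 3.3.**

1. *Let $g\ge0$ and $x\in V(\Sigma_g)$. For $g+k\ge2h$ there are $v_L^{(k)}\in F_L^{\operatorname{Aut}L}$ such that*
$$\langle x\rangle^{(k)}_{\Sigma_g}=D^{1-g}\sum_{[L]}\operatorname{Cor}_L\big(\Sigma_g;v_L^{(k)}\big),\qquad v^{(k)}_L=\frac{x_L}{|\operatorname{Aut}L|}+O(2^{-k}).$$
2. *Let $n=0$ and $g\ge2h$. Then*
$$\langle x_{\rm vac}\rangle_{\Sigma_g}=D^{1-g}\sum_{[L]}\omega_L(g)\operatorname{Cor}_L(\Sigma_g),$$
*where $\omega(g)$ is the unique solution of*
$$\sum_{[L']}\Big(\sum_{p\in\mathcal D(L',L)}\mu_p^{1-g}\Big)\,\omega_{L'}(g)=1\quad\text{for all }[L].\tag{3.1}$$
3. *Let $r$ be the number of classes $[L]$ and put $\zeta=2^{-g}rD$. If $g\ge2h$ and $\zeta<1$, then*
$$\big|\,|\operatorname{Aut}L|\,\omega_L(g)-1\,\big|\le\frac{\zeta}{1-\zeta}.$$
*In particular, all weights are positive once $\zeta<1/2$.*

*Proof.* By Theorem 3.2 the number of classes $[L]$ is finite, and there are unique invariant $v_L^{(k)}$ with
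$$\langle\iota^kx\rangle_{\Sigma_{g+k}}=D^{1-g-k}\sum_{[L]}\operatorname{Cor}_L\big(\Sigma_{g+k};v_L^{(k)}\big).$$
Applying $D^k\pi^k$ and (2.7) gives the first formula of part 1. Applying an invariant form $\phi_{L,w}$ gives
$$[w,x_L]=\sum_{[L']}D^{1-g-k}\,\phi_{L,w}\Big(\operatorname{Cor}_{L'}\big(\Sigma_{g+k};v^{(k)}_{L'}\big)\Big).\tag{3.2}$$

Let $w$ range over the $\operatorname{Aut}L$-invariants. Then (3.2) is a square linear system on a space independent of $k$. It is invertible, because by Theorem 3.2 and (2.6) the $\phi_{L,w}$ span the invariant forms. By (2.9), its matrix differs by $O(2^{-k})$ from the block diagonal matrix with blocks $|\operatorname{Aut}L|\cdot\mathrm{id}$. This proves part 1.

For $x=x_{\rm vac}$ and $k=0$, equation (2.8) turns (3.2) into (3.1). This proves part 2.

By Proposition 2.4 and (2.10), the matrix in (3.1) is $\operatorname{diag}(|\operatorname{Aut}L|)+C$, where $C$ has non-negative entries and row sums at most $\zeta$. Hence $\omega$ is real and $\|\omega\|_\infty\le1+\zeta\|\omega\|_\infty$. It follows that $\|C\omega\|_\infty\le\zeta/(1-\zeta)$, which is part 3. ∎

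**Remark 3.4.**

1. A bound on the genus is necessary in Theorem 3.2. The category $\mathcal C(\mathfrak{sl}_2,13)$ has one Morita class but a reducible torus representation [RR1, Sec. 1], so its correlators do not span the invariants in genus one.
2. The bound must depend on $\mathcal D$. The $s$-th power of the toric code has $\prod_{j=0}^{s-1}(2^j+1)$ Lagrangian algebras [DS2], while $\dim V(\Sigma_g)=4^{sg}$. Injectivity therefore fails for $g\le(s-1)/4$. We do not claim that $2h$ is optimal.

## 4 Completeness of correlators

In this section we prove Theorem 3.2. It is convenient to work with invariant linear forms, and to return to vectors by (2.6) at the end.

### 4.1 Stability in the genus

Let $\Phi_g$ be the space of $\operatorname{PMod}(\Sigma_g)$-invariant linear forms on $V(\Sigma_g)$. An element of $\Phi_g$ defines a form on the state space of every connected surface of genus $g$, compatible with all diffeomorphisms. We denote these forms by the same letter.

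For a non-separating curve $\gamma$, define
$$R:\Phi_{g+1}\to\Phi_g,\qquad R\phi=\phi\circ\iota_\gamma.$$
Any diffeomorphism between two cut surfaces can be isotoped to match the glued-in discs, and it then extends over the handle. Hence $R\phi$ is invariant and does not depend on $\gamma$.

**Proposition 4.1.** *The map $R:\Phi_{g+1}\to\Phi_g$ is injective for $g\ge h-1$ and bijective for $g\ge2h$.*

The proof rests on the following estimate.

**Lemma 4.2.** *Let $S$ be a compact connected surface of genus $h$ with one boundary circle and no framed points. There is a finite set $\Gamma_S$ of non-separating simple closed curves in $S$ such that, for every surface $\Sigma\supset S$, the operator $H_S=\sum_{\gamma\in\Gamma_S}\Pi_\gamma$ on $V(\Sigma)$ satisfies*
$$H_S\ \ge\ \frac{h+1}{2}\Big(\frac{h+1}{D^2}-1\Big)\ >\ 0.$$

*Proof.* Cut $S$ along $h$ disjoint curves to obtain a disc with $h$ pairs of holes. Choose a subsurface $P$ which is a rectangle with $h$ holes, one from each pair. We use coordinates $(x,y)$ on $P$ in which the holes lie in a horizontal row.

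Pick a point $q_-$ below the row and a point $q_+$ above it. For $a=0,\dots,h$, let $\tau_a$ be an arc from $q_-$ to $q_+$, monotone in $y$, with exactly $a$ holes on its left. We take the arcs to coincide near their endpoints and to be disjoint otherwise. For $a<b$, the arcs $\tau_a$ and $\tau_b$ determine a simple closed curve $\gamma_{ab}$ around the holes $a+1,\dots,b$. This curve is non-zero in $H_1(S)$ and hence non-separating. Let $\Gamma_S=\{\gamma_{ab}\}_{a<b}$.

Fix $i\in I$. Let $\Sigma'$ be $\Sigma$ with two further framed points at $q_\pm$, labelled by $i$ with opposite signs. Let
$$U_a:V(\Sigma)\to V(\Sigma')$$
be the operator of the cylinder $\Sigma\times[0,1]$ with an additional $i$-ribbon. This ribbon descends from $q_-\times\{1\}$, follows $\tau_a$, and rises to $q_+\times\{1\}$. We frame it by the constant vector field $\partial_x$.

By (V1), $U_a^\dagger U_b$ is the operator of a cylinder with a closed $i$-ribbon that follows $\tau_b$ at one height and returns along $\tau_a$ at another. To find its framing, fill in the holes of $P$. In the resulting box the knot projects along $\partial_x$ to an embedded rectangle, so its self-linking number is zero. The surface framing of $\gamma_{ab}$ also has self-linking number zero in this box. Therefore
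$$U_a^\dagger U_a=d_i,\qquad U_a^\dagger U_b+U_b^\dagger U_a=O_i(\gamma_{ab})+O_{\bar i}(\gamma_{ab})\quad(a<b).$$
It follows that
$$Y_i:=(h+1)d_i+\sum_{a<b}\big(O_i(\gamma_{ab})+O_{\bar i}(\gamma_{ab})\big)=\Big(\sum_aU_a\Big)^\dagger\Big(\sum_aU_a\Big)\ge0.$$
Moreover $Y_{\mathbf 1}=(h+1)^2$. Using (2.2), we obtain
$$(h+1)+2H_S=D^{-2}\sum_id_iY_i\ \ge\ D^{-2}(h+1)^2.$$
Since $h+1>D^2$, this proves the lemma. ∎

*Proof of Proposition 4.1.* Put $\Sigma=\Sigma_{g+1}$. If $g\ge h-1$, then $\Sigma$ contains a subsurface $S$ as in Lemma 4.2. If $R\phi=0$, then $\phi\Pi_\gamma=0$ for every non-separating $\gamma$. Thus $\phi H_S=0$, and so $\phi=0$.

Now let $g\ge2h$ and $\varphi\in\Phi_g$. For each such subsurface $S$, with a choice of $\Gamma_S$, define a form on $V(\Sigma)$ by
$$\phi_S=\sum_{\gamma\in\Gamma_S}\varphi\,\pi_\gamma\,H_S^{-1}.$$
It has three properties.

(a) *The form $\phi_S$ is invariant under Dehn twists along curves disjoint from $S$.* Such twists commute with $H_S$ and with the $\pi_\gamma$, and $\varphi$ is invariant.

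(b) *If $\gamma'$ is non-separating and disjoint from $S$, then $\phi_S\iota_{\gamma'}=\varphi$.* The operator $H_S$ is invertible on both $V(\Sigma)$ and $V(\Sigma_{\gamma'})$, so $\iota_{\gamma'}$ intertwines the inverses. For $\gamma\in\Gamma_S$ the union $\gamma\cup\gamma'$ does not separate. On the surface cut along both curves we therefore have $\varphi\iota_{\gamma'}=R\varphi=\varphi\iota_\gamma$. Hence
$$\phi_S\iota_{\gamma'}=\sum_{\gamma\in\Gamma_S}\varphi\,\iota_{\gamma'}\pi_\gamma H_S^{-1}=\sum_{\gamma\in\Gamma_S}\varphi\,\iota_\gamma\pi_\gamma H_S^{-1}=\varphi.$$

(c) *If $S$ and $S'$ are disjoint, then $\phi_S=\phi_{S'}$.* By (b),
$$\phi_SH_{S'}=\sum_{\gamma'\in\Gamma_{S'}}\phi_S\iota_{\gamma'}\pi_{\gamma'}=\sum_{\gamma'\in\Gamma_{S'}}\varphi\,\pi_{\gamma'}=\phi_{S'}H_{S'},$$
and $H_{S'}$ is invertible.

Take $S$ and $S'$ to be regular neighbourhoods of the two chains of $2h$ curves
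$$\alpha_1,\beta_1,\gamma_1,\dots,\gamma_{h-1},\beta_h\qquad\text{and}\qquad\beta_{g-h+2},\gamma_{g-h+2},\dots,\gamma_g,\beta_{g+1},\alpha_{g+1}.$$
Each has genus $h$ and one boundary circle. Since $g\ge2h$, they are disjoint, and no generating curve from Section 2.1 meets both. By (a) and (c), $\phi_S\in\Phi_{g+1}$. By (b), $R\phi_S=\varphi$. ∎

**Remark 4.3.** Lemma 4.2 shows that for $g\ge h$ the mapping class group translates of $\iota V(\Sigma_{g-1})$ span $V(\Sigma_g)$. This is the hypothesis of Godfard's conditional homological stability theorem, as described in [DGS, Sec. 1.3]. There it is verified for the $SO(3)$ theories at prime level using density.

A *stable form* is a sequence $\phi=(\phi_g)_{g\ge0}$ with $\phi_g\in\Phi_g$ and $R\phi_{g+1}=\phi_g$. Let $\Phi_\infty$ be the space of stable forms. It contains the $\phi_{L,w}$ by Proposition 2.2. By Proposition 4.1,
$$\Phi_\infty\to\Phi_g\ \text{ is injective for }g\ge h-1\text{ and bijective for }g\ge2h.\tag{4.1}$$

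A stable form extends to disconnected surfaces: attach empty 1-handles until the surface is connected, then apply $\phi$. Two choices of handles can be made disjoint, and by stability each gives the same form as their union.

For a 3-manifold $N$ with ribbon graph and non-empty boundary we put $\phi(N)=\phi(\mathcal Z(N))$. This number has the following properties.

- **(P1)** It depends only on the diffeomorphism type of $N$ with its graph, and it obeys the graphical calculus inside balls.
- **(P2)** It is unchanged by attaching an empty 1-handle or adding a disjoint empty ball.
- **(P3)** It is unchanged if a mapping class of $\partial N$ is applied to $\mathcal Z(N)$.

### 4.2 Networks

We now view a stable form as a function on abstract networks. These are built from four types of *boxes*, whose inputs and outputs are ordered and labelled by elements of $I$.

| box | morphism | inputs | outputs |
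|---|---|---|---|
| $\mathsf m(f)$ | $f\in\mathcal D(k,i\otimes j)$ | $k$ | $i,j$ |
| $\mathsf e(f)$ | $f\in\mathcal D(i\otimes j,\mathbf 1)$ | $i,j$ | none |
| $\mathsf s$ | $\mathrm{id}_{\mathbf 1}$ | none | $\mathbf 1$ |
| $\mathsf t$ | $\mathrm{id}_{\mathbf 1}$ | $\mathbf 1$ | none |

A *network* consists of finitely many boxes, one *terminal* with inputs $X_1,\dots,X_n$, and a label-preserving bijection from all outputs to all inputs. The matched pairs are called *wires*. A network may also contain finitely many closed loops labelled by elements of $I$. No embedding or planar structure is chosen.

Let $\mathcal N$ be the span of the isomorphism classes of networks, modulo linearity in each morphism $f$. Let $\ell_i:\mathcal N\to\mathcal N$ add a loop labelled $i$.

A network $\nu$ has a *thickening* $N(\nu)$, well defined up to diffeomorphism:

- Each box becomes a ball with a coupon whose legs end on the boundary.
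- The terminal becomes $n$ balls, each with a straight ribbon whose outgoing end is the corresponding framed point.
- For each wire we glue discs around the two ribbon ends, matching the framings.
- Each loop becomes a solid torus with a ribbon along its core.

If the result is empty we take an empty ball. A stable form defines a linear form on $\mathcal N$ by $\phi(\nu)=\phi(N(\nu))$.

A *fragment* is a piece of a network with some open inputs and outputs; it may contain bare wires. A *completion* of a linear combination of fragments closes all its terms to networks in the same way. Let $A_i(M)$ be the signed sum of all permutations of $M$ bare wires labelled $i$. Put
$$M_i=\lfloor d_i\rfloor+1\ \text{ if }\theta_i=1,\qquad M_i=1\ \text{ otherwise}.$$
Consider the following relations between fragments.

- **(R1)** Each identity $\sum_r(f_r\otimes\mathrm{id})f'_r=\sum_s(\mathrm{id}\otimes g_s)g'_s$ in $\mathcal D(l,i\otimes j\otimes k)$, with simple intermediate labels, holds for the corresponding pairs of $\mathsf m$-boxes.
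- **(R2)** The box $\mathsf m(c_{i,j}f)$ equals $\mathsf m(f)$ with its outputs interchanged. Here $c$ is the braiding.
- **(R3)** The box $\mathsf m(\mathrm{id}:k\to\mathbf 1\otimes k)$, with $\mathsf t$ attached to its first output, equals a bare wire.
- **(R4)** The box $\mathsf s$ wired to $\mathsf t$ equals the empty fragment. The unconnected pair $\mathsf t,\mathsf s$ equals a bare wire labelled $\mathbf 1$.
- **(R5)** The two zigzags formed from $\mathsf e(e_i)$ and $\mathsf m(e_i'^\dagger)$, with $\mathsf s$ attached to the input of the latter, equal bare wires.
- **(R6)** $\sum_id_i\ell_i=D$.
- **(R7)** $A_i(M_i)=0$ for every $i\in I$.

Let $\mathcal K\subset\mathcal N$ be spanned by the completions of the differences of the two sides of these relations.

**Proposition 4.4.** *Every stable form vanishes on $\mathcal K$.*

For (R7) we need a braided version of the positivity argument of Doplicher, Haag and Roberts [DHR]. Write $c_r$ for the braiding of the $r$-th and $(r+1)$-th factors in a tensor power of $i$.

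**Lemma 4.5.** *Let $\theta_i=1$ and $M>d_i$. If a morphism $y$ with target $i^{\otimes M}$ satisfies $c_ry=-y$ for all $r<M$, then $y=0$.*

*Proof.* Let $E\in\operatorname{End}(i^{\otimes M})$ be the orthogonal projection onto the joint $(-1)$-eigenspace of the unitaries $c_r$. In $\operatorname{End}(i^{\otimes(M+1)})$ put $E'=E\otimes\mathrm{id}$ and
$$b_k=c_kc_{k+1}\cdots c_M\quad(k\le M),\qquad b_{M+1}=\mathrm{id},\qquad Y=\sum_{k=1}^{M+1}(-1)^kb_kE'.$$
The braid relations give $c_jb_l=b_lc_{j-1}$ for $l<j\le M$. Thus, for $l<k$,
$$b_k^{-1}b_l=c_l\cdots c_{M-1}\,c_M\,c_{M-1}^{-1}\cdots c_{k-1}^{-1}.$$
There are $2M-k-l+1$ factors other than $c_M$, and $E'$ absorbs each of them with a sign. The partial trace of $c_M$ is $\theta_i=1$. Hence
$$(-1)^{k+l}\operatorname{tr}(E'b_k^{-1}b_lE')=-\operatorname{tr}E.$$
By taking adjoints, the same holds for $l>k$. For $l=k$ the trace is $d_i\operatorname{tr}E$. Therefore
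$$0\le\operatorname{tr}(Y^\dagger Y)=(M+1)(d_i-M)\operatorname{tr}E.$$
This forces $E=0$, and so $y=Ey=0$. ∎

*Proof of Proposition 4.4.* In (R1), (R3) and (R5) each fragment is a tree. It thickens to a ball, and the relation is an identity of the graphical calculus in this ball. For (R2), a diffeomorphism of the ball which interchanges the two outgoing points and preserves their framings undoes the braiding. These four relations therefore follow from (P1).

Relation (R4) follows from (P2), since ribbons labelled $\mathbf 1$ can be erased.

For (R6), add an empty solid torus to a thickened network. By (P2) this does not change the value of $\phi$. The modular $S$-transformation of its boundary sends it to $D^{-1}\sum_id_i$ times the solid torus with core $i$. Now apply (P3).

For (R7) with $\theta_i\ne1$, apply the Dehn twist along the meridian of a wire or loop labelled $i$. By (P3), $\phi(\nu)=\theta_i\phi(\nu)$, so $\phi(\nu)=0$.

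Finally let $\theta_i=1$ and $M=M_i$, and fix a completion of $A_i(M)$. Let $N'$ be the thickening of the part outside the fragment, with bare wires thickened to balls. For $y\in\operatorname{End}(i^{\otimes M})$ and $\sigma\in S_M$, let $N_\sigma(y)$ be obtained by gluing a ball with coupon $y$ to $N'$. Its inputs are glued in a fixed order and its outputs are glued according to $\sigma$. Put
$$\Lambda(y)=\sum_{\sigma\in S_M}\operatorname{sgn}(\sigma)\,\phi(N_\sigma(y)).$$
The ball with coupon $\mathrm{id}$ consists of $M$ thickened wires joined by $M-1$ empty 1-handles. By (P2), $\Lambda(\mathrm{id})$ is the value of $\phi$ on the given completion.

As for (R2), $N_\sigma(c_ry)$ is diffeomorphic to $N_{\sigma'}(y)$, where $\sigma'$ differs from $\sigma$ by a transposition. Thus $\Lambda(c_ry)=-\Lambda(y)$. Write $\Lambda(y)=\operatorname{tr}(y_0^\dagger y)$. Then $c_ry_0=-y_0$ for all $r$, and Lemma 4.5 gives $\Lambda=0$. ∎

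Closing the last wire of $A_i(M)$ gives $(\ell_i-M+1)A_i(M-1)$. By (R7), for $0\le q\le M_i$, all completions of
$$(\ell_i-q)(\ell_i-q-1)\cdots(\ell_i-M_i+1)\,A_i(q)\tag{4.2}$$
lie in $\mathcal K$. The case $q=0$ shows that the commuting operators $\ell_i$ are diagonalisable on $\mathcal N/\mathcal K$, with eigenvalues in $\{0,\dots,M_i-1\}$. Together with (R6), this gives a finite decomposition
$$\mathcal N/\mathcal K\cong\bigoplus_{\mathbf n}\mathcal N/\mathcal K_{\mathbf n},\qquad \mathcal K_{\mathbf n}=\mathcal K+\sum_i(\ell_i-n_i)\mathcal N.\tag{4.3}$$
Here $\mathbf n=(n_i)_{i\in I}$ runs over the integer tuples with $0\le n_i<M_i$ and $\sum_id_in_i=D$. The case $q=n_i+1$ of (4.2) shows that $\mathcal K_{\mathbf n}$ contains all completions of $A_i(n_i+1)$.

### 4.3 Reconstruction of the algebras

Fix $\mathbf n$ as in (4.3), and put
$$W_i=\mathbb C^{n_i},\qquad W=\bigotimes_{a=1}^nW_{X_a},\qquad L=\bigoplus_iW_i\otimes i,\qquad G=\prod_iGL(W_i).$$
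Then $W_i=\mathcal D(i,L)$, and $G$ is the automorphism group of the object $L$. The conditions on $\mathbf n$ give $\theta_L=\mathrm{id}$ and $\dim L=D$.

Let $\mathcal E$ be the finite-dimensional space of assignments $T$, linear in $f$, of tensors
$$T\mathsf m(f)\in\operatorname{Hom}(W_i\otimes W_j,W_k),\quad T\mathsf e(f)\in W_i\otimes W_j,\quad T\mathsf s\in W_{\mathbf 1}^*,\quad T\mathsf t\in W_{\mathbf 1}.$$
Thus an input labelled $i$ carries $W_i$ and an output carries $W_i^*$. To evaluate a network, place a vector $w\in W$ on the terminal, contract along the wires, and replace each loop labelled $i$ by $n_i$. This defines a linear map
$$\operatorname{ev}:\mathcal N\to(\mathbb C[\mathcal E]\otimes W^*)^G.$$
Relations (R1)–(R5) become polynomial equations on $\mathcal E$. Let $J\subset\mathbb C[\mathcal E]$ be the ideal they generate, and let $\mathcal X=\operatorname{Spec}(\mathbb C[\mathcal E]/J)$.

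**Lemma 4.6.** *Each closed point $T$ of $\mathcal X$ defines a Lagrangian algebra structure on $L$, for which $T\mathsf e(e_i)=d_i^{-1}\kappa_i$. The scheme $\mathcal X$ is reduced and has finitely many $G$-orbits.*

*Proof.* By semisimplicity, the tensors $T\mathsf m(f)$ are equivalent to a morphism $m:L\otimes L\to L$, via
$$T\mathsf m(f)(a\otimes a')=m(a\otimes a')f.$$
Put $\eta=T\mathsf t$ and $\varepsilon=T\mathsf s$.

Relations (R1)–(R3) say that $m$ is associative and commutative with unit $\eta$. Relation (R4) says that $W_{\mathbf 1}=\mathbb C\eta$ and $\varepsilon\eta=1$. Relation (R5) says that the pairing $(a',a)\mapsto\varepsilon m(a'\otimes a)e_i'^\dagger$ on $W_{\bar i}\times W_i$ is non-degenerate, with inverse $T\mathsf e(e_i)$. Hence $L$ is Frobenius and therefore Lagrangian. By (2.3), the inverse pairing is $d_i^{-1}\kappa_i$.

The same translation applies over any commutative $\mathbb C$-algebra. It shows that $m$ determines $\eta$, then $\varepsilon$, and then $T\mathsf e$. A tangent vector to $\mathcal X$ at $T$ is therefore determined by its component $\dot m$.

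We now use the standard rigidity argument for separable algebras. Associativity gives
$$m(\dot m\otimes\mathrm{id})+\dot m(m\otimes\mathrm{id})=m(\mathrm{id}\otimes\dot m)+\dot m(\mathrm{id}\otimes m).$$
Put $\xi=D^{-1}m(\mathrm{id}\otimes\dot m)(\Delta\eta\otimes\mathrm{id})\in\operatorname{End}(L)$. Insert the second leg of the separability element $D^{-1}\Delta\eta$ into the first argument of this identity, and multiply from the left by its first leg. The Frobenius property gives
$$\dot m=m(\xi\otimes\mathrm{id})+m(\mathrm{id}\otimes\xi)-\xi m.$$

Thus every tangent vector at $T$ is tangent to the orbit $G.T$. The Zariski tangent space then has dimension $\dim G.T\le\dim_T\mathcal X$. So $\mathcal X$ is smooth at $T$ and the orbit is open. Since $\mathcal X$ is of finite type, there are finitely many orbits. ∎

**Lemma 4.7.** *If $\nu\in\mathcal N$ and $\operatorname{ev}(\nu)$ vanishes at every closed point of $\mathcal X$, then $\nu\in\mathcal K_{\mathbf n}$.*

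*Proof.* We first show that $\ker(\operatorname{ev})\subset\mathcal K_{\mathbf n}$. Modulo the $(\ell_i-n_i)\mathcal N$ we may discard loops. Choose bases of the morphism spaces in the table of boxes. There are then finitely many kinds of boxes, and $\mathcal E$ is a direct sum of one tensor space for each kind.

Fix the number of boxes of each kind, which fixes a multidegree in $\mathbb C[\mathcal E]$, and number the boxes. If for some label the numbers of inputs and outputs differ, there are no networks and no non-zero invariants of this multidegree. Otherwise let $q_i$ be the number of inputs labelled $i$. The wirings are indexed by $\prod_iS_{q_i}$. As a multilinear function of the box tensors and of $w$, evaluation is the natural map
$$\bigotimes_i\mathbb C[S_{q_i}]\longrightarrow\bigotimes_i\operatorname{End}(W_i^{\otimes q_i})^{GL(W_i)}.$$

By Schur–Weyl duality this map is onto, and its kernel is the ideal generated by the antisymmetrisers on $n_i+1$ letters. Elements of this ideal are sums of completions of the $A_i(n_i+1)$. Forgetting the numbering of the boxes amounts to taking coinvariants of a finite group on both sides, which is exact. This proves $\ker(\operatorname{ev})\subset\mathcal K_{\mathbf n}$.

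Now suppose that $\operatorname{ev}(\nu)$ vanishes at the closed points of $\mathcal X$. Since $\mathcal X$ is reduced, $\operatorname{ev}(\nu)\in(J\otimes W^*)^G$.

Choose finitely many relations $\rho$ spanning (R1)–(R5). Each is an equivariant polynomial map from $\mathcal E$ to the tensor space $\mathcal E_\rho$ of its open inputs and outputs. We obtain an equivariant surjection
$$\bigoplus_\rho\mathbb C[\mathcal E]\otimes\mathcal E_\rho^*\otimes W^*\longrightarrow J\otimes W^*.$$
Since $G$ is reductive, it is still surjective on invariants.

By the Schur–Weyl argument above, the invariants on the left are spanned by networks with one additional box of the shape of $\rho$. The surjection substitutes the relation $\rho$ for this box. Thus $\operatorname{ev}(\nu)=\operatorname{ev}(\nu')$ for some $\nu'\in\mathcal K$, and $\nu-\nu'\in\ker(\operatorname{ev})\subset\mathcal K_{\mathbf n}$. ∎

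*Proof of Theorem 3.2.* Choose one point in each $G$-orbit of $\mathcal X$, for each $\mathbf n$. By Lemma 4.6 this gives finitely many Lagrangian algebras $L$, and for each of them $W=F_L^*$. Write $\operatorname{ev}_L:\mathcal N\to W^*=F_L$ for evaluation at the corresponding point. By (4.3), Lemma 4.7 and equivariance, the common kernel of the $\operatorname{ev}_L$ is contained in $\mathcal K$.

Let $\phi\in\Phi_\infty$. By Proposition 4.4 it vanishes on this common kernel. Hence there are $w_L\in F_L^*$ with
$$\phi(\nu)=\sum_L[w_L,\operatorname{ev}_L(\nu)]\quad\text{for all }\nu\in\mathcal N.\tag{4.4}$$

Let $f\in V_{\mathbf i}$. By semisimplicity, $f$ is a linear combination of planar trees of $\mathsf m$-boxes rooted at $\mathsf s$. Attach the terminal to the first $n$ outputs and $\mathsf e(e_{i_k})$ to the $k$-th remaining pair. If $n=g=0$, use a multiple of the empty network instead. This gives an element $\nu_f\in\mathcal N$.

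The thickening of $\nu_f$ is the standard handlebody of (V2), so $\phi(\nu_f)=\phi(f)$. By Lemma 4.6 and (2.5), $[w,\operatorname{ev}_L(\nu_f)]=\phi_{L,w}(f)$. Equation (4.4) therefore says that $\phi=\sum_L\phi_{L,w_L}$. Since $\phi_{L,\psi.w}=\phi_{L,w}$ for $\psi\in\operatorname{Aut}L$, we may replace each $w_L$ by its average over this finite group. Thus the map
$$\bigoplus_{[L]}(F_L^*)^{\operatorname{Aut}L}\to\Phi_\infty,\qquad(w_L)\mapsto\sum_{[L]}\phi_{L,w_L},$$
is onto.

Suppose that $(w_L)$ lies in its kernel. Evaluate on $D^{1-g}\operatorname{Cor}_{L'}(\Sigma_g;v)$ and let $g\to\infty$. By (2.9), $|\operatorname{Aut}L'|\,[w_{L'},v]=0$ for all $v$, so $w_{L'}=0$. The map is therefore an isomorphism.

Together with (4.1), this proves the theorem for invariant forms. The involution $L\mapsto L^\dagger$ permutes the isomorphism classes, and $w\mapsto w^\dagger$ matches the invariant insertions. By (2.6), the statement for invariant vectors follows. ∎

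## 5 Irreducibility in large genus

In this section we decide when the ensemble consists of a single CFT, as in the correspondence of [RR2]. Let $\mathcal C$ be a unitary MFC. Write $r(\mathcal C)$ for the number of Morita classes of simple special symmetric Frobenius algebras in $\mathcal C$, and put $g_0=2\lfloor(\dim\mathcal C)^2\rfloor$.

**Theorem 5.1.** *For $g\ge g_0$ and no framed points, the commutant of the mapping class group on $V^{\mathcal C}(\Sigma_g)$ has dimension $r(\mathcal C)$. The following are equivalent.*

1. *$r(\mathcal C)=1$.*
2. *$V^{\mathcal C}(\Sigma_g)$, without framed points, is irreducible for some $g\ge g_0$.*
3. *$V^{\mathcal C}(\Sigma_g)$ is irreducible or zero for all $g\ge g_0$ and all choices of framed points with simple labels.*
4. *For all sufficiently large $g$, the average $\langle x_{\rm vac}\rangle_{\Sigma_g}$ is proportional to the partition function of a single CFT.*

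*Proof.* Let $\mathcal D=\mathcal C\boxtimes\mathcal C^{\rm rev}$. By Remark 2.3 the commutant is the space of invariants in $V(\Sigma_g)$. By Theorem 3.2 it is isomorphic to
$$\bigoplus_{[A]}F_{Z(A)}^{\operatorname{Aut}Z(A)}.$$
For $n=0$ each summand is one-dimensional. This gives the dimension formula and, by Schur's lemma, the implication 2 ⇒ 1.

If $r(\mathcal C)=1$, the only algebra is $Z(\mathbf 1)=\bigoplus_ll\boxtimes\bar l$. It is multiplicity-free, so the commutant has dimension at most one for any simple labels. The representation is unitary, so 1 ⇒ 3. The implication 3 ⇒ 2 holds because the state space without framed points is non-zero.

Finally, for large $g$ the partition functions are linearly independent by Theorem 3.2, and all their weights are positive by Theorem 3.3. This gives 1 ⇔ 4. ∎

**Corollary 5.2.** *Let $\mathcal C=\mathcal C(\mathfrak{sl}_2,k)$ and let $\Sigma_g$ have genus $g\ge g_0$ and no framed points. Then $V^{\mathcal C}(\Sigma_g)$ is*

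- *irreducible if $k$ is odd or $k=2$;*
- *a sum of three pairwise non-isomorphic irreducibles if $k=10,16,28$;*
- *a sum of two non-isomorphic irreducibles otherwise.*

*Proof.* The Morita classes correspond to the ADE diagrams with Coxeter number $k+2$ [Os]. Their number is $1$, $3$ and $2$ in the three cases. The commutant is semisimple, and a semisimple complex algebra of dimension at most three is commutative. ∎

**Remark 5.3.** Irreducibility in every genus was known for $k+2$ prime [Ro] and for $k=2$ [JLL, RR2]. Korinman treated genus two when $k+2$ is twice an odd prime, the square of an odd prime, or a suitable product of two odd primes. He also treated some individual levels in higher genus [Ko]. Invariant subspaces coming from Frobenius algebras were constructed in [AF].

The case where $k+2$ is the square of an odd prime is listed as open in [RR2, Sec. 4.1]. Corollary 5.2 settles it, together with every other level, for $g\ge g_0$. It makes no statement about the finitely many smaller genera.

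## 6 Applications to 3D gravity

In this section we interpret Theorem 3.3 as a sum over topologies.

### 6.1 The sum over Heegaard splittings

Let $x=\mathcal Z(N)$ for a 3-manifold $N$ with boundary $\Sigma_g$, possibly containing Wilson lines. Attach $k$ empty 1-handles to $N$, reglue the boundary by $f\in\operatorname{PMod}(\Sigma_{g+k})$, and attach $k$ 2-handles. This gives a manifold $N_f$ with boundary $\Sigma_g$. If $N$ is an empty handlebody, every compact connected oriented 3-manifold with boundary $\Sigma_g$ arises in this way.

By (V3), $\mathcal Z(N_f)=D^k\pi^k(f.\iota^kx)$. Let $\mathbb E_k$ denote the limiting mean over $f$ along the random walk of Section 3.1. Theorem 3.3 gives
$$\lim_{k\to\infty}\mathbb E_k\,\mathcal Z(N_f)=D^{1-g}\sum_{[L]}\frac{\operatorname{Cor}_L(\Sigma_g;x_L)}{|\operatorname{Aut}L|}.\tag{6.1}$$

For the vacuum seed this is the Siegel–Weil formula proposed in [DS1, Ba]. It now holds without a completeness assumption, for arbitrary seeds and insertions, and with exponential convergence. Unphysical invariants are absent as soon as $g+k\ge2h$, before the limit is taken.

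Only $\operatorname{Aut}L$-invariant insertions occur in (6.1). In this sense the sum over topologies sees only the singlet sector of the symmetry group of each boundary CFT.

### 6.2 A mass formula

Let $n=0$, and let $M_f$ be the closed 3-manifold with genus $g$ Heegaard splitting $f$. We write $\mathbb E$ for the limiting mean over $f$. The following formula was proposed in [Ba, DS2].

**Corollary 6.1.** *For $g\ge2h$,*
$$\mathbb E\,\mathcal Z(M_f)=\sum_{[L]}\omega_L(g)=\sum_{[L]}\frac1{|\operatorname{Aut}L|}+O(2^{-g}).$$
*Moreover, $\mathcal D$ is the Drinfeld centre of a fusion category if and only if $V(\Sigma_{2h})$ contains a non-zero invariant vector.*

*Proof.* We have $\mathcal Z(M_f)=(x_{\rm vac},f.x_{\rm vac})$. By (2.1) and (2.4), $(x_{\rm vac},\operatorname{Cor}_L(\Sigma_g))=D^{g-1}$. The formula now follows from parts 2 and 3 of Theorem 3.3. The last statement follows from Theorem 3.2, since $\mathcal D$ is a Drinfeld centre exactly when it has a Lagrangian algebra [DMNO]. ∎

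**Example 6.2.** The toric code has $D=2$ and two Lagrangian algebras, each with two automorphisms. By Proposition 2.4, the matrix in (3.1) has diagonal entries $2$ and off-diagonal entries $2^{1-g}$. Hence
$$\omega_L(g)=\frac1{2+2^{1-g}},\qquad \mathbb E\,\mathcal Z(M_f)=\frac1{1+2^{-g}}.$$
This agrees with the direct sum over the symplectic group in [DS2, Sec. 3.1], whose normalisation differs by a factor $D$.
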